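\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\Lt}{\otimes^{\mathbf{L}}}
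\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ob}{ob}

\begin{document}
\title{On the obstruction space of rational surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the obstruction space of every rational surface singularity $X$ is the whole cotangent module $T^2_X$. Equivalently, the minimal number of equations for the base space of the semi-universal deformation is $\dim T^2_X$. This extends a result of de Jong and van Straten for singularities with reduced fundamental cycle, and it shows that the correction term $c(X)$ of Christophersen and Gustavsen always counts actual equations. All the obstructions already occur on the first infinitesimal neighborhood of the Artin component.
\end{abstract}
\maketitle

\section{Introduction}

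The base space of the semi-universal deformation of an isolated singularity $X$ has embedding dimension $\dim T^1_X$, and it can be defined by $\dim T^2_X$ equations. The second number is only an upper bound. The minimal number of equations is the dimension of the \emph{obstruction space}, the subspace of $T^2_X$ formed by the classes which really obstruct a deformation.

For rational surface singularities the cotangent modules have been computed in increasing generality, see \cite{BC}, \cite{JS2}, \cite{dJ}. If $X$ has embedding dimension $e\geq4$ and blowup $\hX$, then by Christophersen and Gustavsen \cite{CG}
\begin{equation}\label{formulas}
\begin{aligned}
\dim T^1_X&=(e-4)+\dim T^1_{\hX}+c(X),\\
\dim T^2_X&=(e-2)(e-4)+\dim T^2_{\hX}+c(X).
\end{aligned}
\end{equation}
Gustavsen \cite{Gu} studied the correction term $c(X)\geq 0$ for almost reduced fundamental cycles and showed that it can be positive. To read the second formula as a statement about deformations, one must know how much of $T^2_X$ consists of obstructions. It is pointed out in the introduction of \cite{CG} that all of it does in the known cases. These include cyclic quotients \cite{Arn}, quadruple points \cite{JS1} and singularities with reduced fundamental cycle \cite{JS2}.

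We settle the general case. Write the local ring of the base space as $Q/\fj$, where $(Q,\fn)$ is a power series ring in $\dim T^1_X$ variables, and let $\fa\subset Q$ be the ideal of the Artin component.

\begin{theorem*}
Let $X$ be a rational surface singularity over $\CC$. Then the obstruction map $(\fj/\fn\fj)^*\to T^2_X$ is an isomorphism. Thus the minimal number of equations for the base space is
\[
\dim T^2_X=\sum_\nu\big((e_\nu-2)(e_\nu-4)+c(X_\nu)\big),
\]
where $X_\nu$ runs through $X$ and its infinitely near singularities, and only those of embedding dimension $e_\nu\geq4$ are counted.

Furthermore $\fj\cap\fa^2\subset\fn\fj$, so a minimal system of equations remains minimal modulo $\fa^2$.
\end{theorem*}

The usual source of lower bounds in this subject is a \emph{good maximal deformation}, whose general fiber has a cone over a rational normal curve for each $X_\nu$, see \cite{JS1}, \cite{JS2}, \cite{dJ}. By semicontinuity such a deformation shows that at least $\sum(e_\nu-2)(e_\nu-4)$ equations are needed. This bound misses the correction terms. Moreover, Stevens \cite{St} showed that good maximal deformations need not exist.

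Our proof never deforms to more than two cones at a time. In section \ref{roots} we study the loci in the deformation space of the resolution where one cycle of arithmetic genus zero lifts, or where two orthogonal ones do. In section \ref{forms} we use all these loci to construct a sheaf $\cP$ which is filtered by Cohen--Macaulay sheaves. In section \ref{mainproof} we show by induction on blowups that $\cP$ detects all of $T^2_X$. The filtration is what allows us to restrict to the locus where the blowup deforms without losing information.

\section{Notation and preliminaries}

\subsection{Results and notation on rational singularities}\label{rational}

We work with complex analytic germs and shrink representatives when necessary. Let $X$ be a rational surface singularity with maximal ideal $\fm$, multiplicity $m$ and embedding dimension $e=m+1$. Let $\tX$ be the minimal resolution, with exceptional curve $E=\bigcup E_j$ and canonical divisor $K$, and put $b_j=-E_j^2\geq2$. For a cycle $A$ supported on $E$ put $\chi(A)=-A\cdot(A+K)/2$, so that
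\[
\chi(A+A')=\chi(A)+\chi(A')-A\cdot A'.
\]
By \cite{Ar1} we have $\chi(A)\geq1$ for all $A>0$. The fundamental cycle $Z$ satisfies $\chi(Z)=1$, $Z^2=-m$ and $\fm\cO_{\tX}=\cO(-Z)$.

A \emph{root} is a cycle $D>0$ with $\chi(D)=1$. We put $m_D=-D^2=K\cdot D+2$. A root has connected support, and
\[
h^0(\cO_D)=1,\qquad h^1(\cO_D)=h^0(\cO_D(D))=0,\qquad h^1(\cO_D(D))=m_D-1.
\]
Every root satisfies $D\leq Z$, and hence $m_D\leq m$. Indeed, write $D-Z=A-A'$ with $A,A'\geq0$ without common components. If $A>0$, then $\chi(D)=\chi(Z-A')+\chi(A)-(Z-A')\cdot A\geq2$.

Let $p$ be a point on the exceptional curve of the blowup $\hX$. Choose generators $x_0,\dots,x_m$ of $\fm$ such that $f=x_0$ generates $\fm\cO_{\hX,p}$, and put $u_j=x_j/f$ for $j\geq1$. Let $F_1,\dots,F_k$ be minimal equations for $X\subset\CC^{m+1}$. We need the following results.

\begin{theorem}\label{known}
\begin{enumerate}
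\item \textup{(Tjurina \cite{Tj})} The surface $\hX$ is obtained from $\tX$ by contracting the curves with $Z\cdot E_j=0$.
\item \textup{(Wahl \cite{Wa2})} The initial forms of a minimal free resolution of $\cO_X$ give a minimal resolution of the tangent cone. The $F_i$ have order two, and the initial forms of all later maps are linear.
\item \textup{(\cite[Section 2]{CG})} In the coordinates $f,u_1,\dots,u_m$ the ideal of $\hX$ at $p$ is generated by the $\widehat F_i=F_i/f^2$. The relations among them are generated by the $r/f$, where $r$ runs through the relations among the $F_i$.
\item \textup{(see \cite{BC})} If $m\leq3$, then $T^2_X=0$.
\end{enumerate}
\end{theorem}

\subsection{Cotangent cohomology and obstructions}\label{cotangent}

We use the description of \cite{LS}. A class in $T^2_X$ is represented by a homomorphism $\phi$ from the module of relations among the $F_i$ to $\cO_X$ which vanishes on the Koszul relations. The class is zero if $\phi(r)=\sum r_i\psi_i$ for some $\psi_i\in\cO_X$.

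The obstruction map $\ob:(\fj/\fn\fj)^*\to T^2_X$ is injective, and it computes all obstructions in the following sense. Let $C'\to C$ be a surjection of local Artin algebras with kernel $\CC$. If a deformation over $C$ is induced by $Q/\fj\to C$, and $h:Q\to C'$ lifts this map, then the obstruction to extending the deformation to $C'$ is $\ob(h|_\fj)$.

\subsection{Deformations of the resolution}\label{families}

We refer to \cite{Ar2}, \cite{La1}, \cite{La2}, \cite{Wa1} and \cite{Wa3} for the facts in this section. Let $Y\to S$ be a deformation of $\tX$ over a smooth germ $(S,0)$, and put $B=\cO_{S,0}$. It blows down by a projective map $\pi:Y\to\cX$ to a deformation $\cX\subset S\times\CC^{m+1}$ of $X$. For a finite $B$-module $I$ we have $\pi_*(\cO_Y\otimes_BI)=\cO_\cX\otimes_BI$, and the higher direct images vanish. Each $Y_s\to X_s$ is the minimal resolution of a surface with rational singularities. The semi-universal deformation of $\tX$ has a smooth base, which maps finitely onto the Artin component.

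\begin{definition}
We call $Y\to S$ \emph{full} if for each $s\in S$ the Kodaira--Spencer map
\[
T_sS\longrightarrow\bigoplus_CH^1(C,\cO_C(C))
\]
is surjective. Here $C$ runs through the compact irreducible curves of $Y_s$. We write $\beta(s)=\sum_C(-C^2-1)$ for the dimension of the target.
\end{definition}

The semi-universal deformation of $\tX$ is full. Indeed $T_sS\to H^1(\Theta_{Y_s})$ is onto by openness of versality, the sheaf map $\Theta_{Y_s}\to\bigoplus\cO_C(C)$ is onto, and coherent sheaves on $Y_s$ have no $H^2$. If $Y\to S$ is full, then so is its restriction to a neighborhood of the exceptional curve over a singular point of $\hX$.

For a root $D$, let $S_D$ be the relative Douady space of compact effective divisors in the fibers $Y_s$ with homology class $D$. Let $\cD\to S_D$ be the universal divisor, with fibers $D_s$. The map $S_D\to S$ is proper because $\pi$ is projective. It is injective by negative definiteness, and unramified because $H^0(\cO_{D_s}(D_s))=0$. So $S_D$ is a closed subspace of $S$, and by deformation theory it is locally defined by $h^1(\cO_D(D))=m_D-1$ equations. Only finitely many homology classes have $\chi=1$. After shrinking $S$, every root of every $Y_s$ is therefore of the form $D_s$ for a root $D$ of $\tX$.

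\subsection{The sheaves $\cF^i(I)$}

Let $\mathbb L$ be the complex $\cO_\cX^{l'}\to\cO_\cX^l\to\cO_\cX^k\to\cO_\cX^{m+1}$, in homological degrees $3,\dots,0$. Its maps are given by a presentation of the relations modulo the Koszul relations, by the relations themselves, and by the relative Jacobian matrix of $\cX$. For a $B$-module $I$ of finite length and $i=1,2$ put
\[
T^i(I)=H^i\big(\Hom(\mathbb L,\cO_\cX\otimes_BI)\big),\qquad
\cF^i(I)=\mathcal H^i\big(\mathcal Hom(\pi^*\mathbb L,\cO_Y\otimes_BI)\big).
\]
Thus $T^i(I)$ is relative cotangent cohomology, and $T^i(\CC)=T^i_X$. As in \cite[Section 1.3]{CG}, the hypercohomology spectral sequence gives an exact sequence, natural in $I$,
\begin{equation}\label{localglobal}
H^1(\tX,\cF^1(I))\longrightarrow T^2(I)\longrightarrow H^0(\tX,\cF^2(I)).
\end{equation}

\section{Deformations of roots}\label{roots}

The loci $S_D$ were studied in \cite{Wa3}, \cite{La1} and \cite{Ka}, and the smoothing of roots goes back to Karras \cite{Ka}. We need precise codimension estimates. As in \cite{St}, we compare multiplicities with the number
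\[
\beta(D)=\sum_{E_j\leq D}(b_j-1).
\]
The comparison is made by randomized rounding, a standard device in combinatorial optimization.

\begin{lemma}\label{inequality}
Let $D$ be a root.
\begin{enumerate}
\item If $D$ is reduced with $n$ components, then $\beta(D)=(m_D-1)+(n-1)$. If $D$ is not reduced, then $\beta(D)\geq(m_D-1)+3$.
\item If $Z\cdot D=0$, then $\beta(Z)\geq(m-1)+(m_D-1)+1$. If in addition $Z$ is not reduced, then $\beta(Z)\geq(m-1)+(m_D-1)+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reduced case of (1) is immediate. If $Z$ is reduced and $Z\cdot D=0$, then $Z$ has at least $D\cdot(Z-D)=m_D$ nodes. This gives the reduced case of (2).

For the other cases, let $D_1,\dots,D_h$ be pairwise orthogonal roots whose supports together form a tree with $n$ vertices. Put $\beta=\beta(\sum D_i)$. Let $\theta_1,\dots,\theta_h,w$ be independent and uniformly distributed in $[0,1)$, and put
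\[
\gamma=\sum_i\theta_iD_i=\sum_j\gamma_jE_j,\qquad A=\sum_j\lfloor\gamma_j+w\rfloor E_j,\qquad\xi=A-\gamma.
\]
Then $0\leq A\leq\sum D_i$.

Fix $\gamma$. The coefficient $A_j$ takes only the integer values adjacent to $\gamma_j$, and its mean is $\gamma_j$. The same is true of $A_j-A_l$ and $\gamma_j-\gamma_l$. So $\xi$ has mean zero, and $\xi_j^2$ and $(\xi_j-\xi_l)^2$ have means $\sigma(\gamma_j)$ and $\sigma(\gamma_j-\gamma_l)$, where $\sigma(t)=\{t\}(1-\{t\})$.

Now let $\gamma$ vary. A nonzero integral combination of the $\theta_i$ is uniformly distributed modulo $1$, and $\int_0^1\sigma=1/6$. If $v_j$ is the valence of $E_j$ in the tree, then
\[
-\xi^2=\sum_j(b_j-v_j)\xi_j^2+\sum_{\text{edges }jl}(\xi_j-\xi_l)^2.
\]
Hence the expectation of $-\xi^2$ is $(\beta+1-n_0)/6$, where $n_0\geq0$ is the number of edges on which $\gamma_j=\gamma_l$ identically. By orthogonality
\[
\EE\chi(\gamma)=\sum_i\Big(\frac{m_{D_i}}6-\frac{m_{D_i}-2}4\Big)=\frac h2-\frac1{12}\sum_im_{D_i}.
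\]
Since $\EE\chi(A)=\EE\chi(\gamma)+\frac12\EE(-\xi^2)$, we obtain
\begin{equation}\label{rounding}
\beta-\sum_i(m_{D_i}-1)=12\,\EE\chi(A)-5h-1+n_0.
\end{equation}

Take $h=1$ and $D_1=D$, with largest coefficient $r\geq2$. Then $A=0$ with probability $1/(2r)$, and otherwise $\chi(A)\geq1$. So $\EE\chi(A)\geq3/4$, and \eqref{rounding} proves (1).

For (2) take $D_1=Z$ and $D_2=D$. By \eqref{rounding} it suffices to show that $\EE\chi(A)>1$. The substitution $(\theta_1,\theta_2,w)\mapsto(1-\theta_1,1-\theta_2,1-w)$ shows that $A$ and $Z+D-A$ have the same distribution. As $\chi(Z+D)=2$, we always have
\[
\chi(A)+\chi(Z+D-A)\geq2.
\]
We must see that this is strict with positive probability. Since $Z$ is not reduced, $\lfloor\theta_1Z+wE\rfloor$ takes some value $A_0$ with $0<A_0<Z$ on an open set of $(\theta_1,w)$. It then also takes the value $Z-A_0$ on an open set. Because $Z\cdot D=0$, we may assume $A_0\cdot D\leq0$. Taking $\theta_2$ close to $1$, we find that $A=A_0+D$ with positive probability. For this value $\chi(A)\geq2$ and $\chi(Z+D-A)=\chi(Z-A_0)\geq1$.
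\end{proof}

From now on $Y\to S$ is a full family.

\begin{lemma}\label{codim}
If $V\subset S$ is an irreducible analytic subset and $s\in V$ is general, then $\beta(s)\leq\codim V$.
\end{lemma}

\begin{proof}
Let $s$ be a smooth point of $V$ which lies only on those $S_D$ that contain $V$. Every compact irreducible curve in $Y_s$ is a root, so it lifts over $V$. Hence $T_sV$ lies in the kernel of the Kodaira--Spencer map, and this kernel has codimension $\beta(s)$.
\end{proof}

\begin{proposition}\label{oneroot}
Let $D$ be a root.
\begin{enumerate}
\item The space $S_D$ is a normal local complete intersection of codimension $m_D-1$ in $S$. The set where $D_s$ is not reduced has codimension at least $3$ in $S_D$.
\item Where $D_s$ is reduced, $S_D$ is smooth, and the smoothing parameters of the nodes of $D_s$ are part of a coordinate system on $S_D$.
\item The closure $\partial_D$ of the set where $D_s$ is reduced and singular is, with its reduced structure, a Cartier divisor on $S_D$.
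\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{inequality}(1) to $D_s$, and then Lemma \ref{codim}. This shows that $S_D$ has codimension at least $m_D-1$ in $S$, and that the non-reduced locus has codimension at least $m_D+2$. As $S_D$ is defined by $m_D-1$ equations, it is a local complete intersection.

Suppose that $D_s$ is reduced, with $n$ components $C$. The map $\bigoplus\cO_C(C)\to\cO_{D_s}(D_s)$ has cokernel of finite length, so $T_sS\to H^1(\cO_{D_s}(D_s))$ is onto. Its kernel is $T_sS_D$. Hence $S_D$ is smooth at $s$. If a vector in $T_sS_D$ kills the $n-1$ smoothing parameters, then every $C$ lifts to first order. Such vectors therefore lie in a subspace of $T_sS$ of codimension $\beta(D_s)=(m_D-1)+(n-1)$. This proves (2), and $S_D$ is normal by Serre's criterion.

For (3), let $\omega_\cD$ be the relative dualizing sheaf of $\cD\to S_D$. The relative differential of a local equation for $\cD\subset Y\times_SS_D$ defines a Koszul complex of vector bundles on $\cD$,
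\begin{equation}\label{koszul}
\cO(-\cD)|_\cD\longrightarrow\Omega_{Y/S}|_\cD\longrightarrow\omega_\cD.
\end{equation}
Its derived direct image is a perfect complex on $S_D$, which is acyclic where $D_s$ is smooth. Its determinant is thus a line bundle with a canonical meromorphic section \cite{KM}. Near a node $uv=\delta$ over a general point of $\partial_D$, the complex \eqref{koszul} resolves $\cO_\cD/(u,v)\cong\cO_{\partial_D}$. So the divisor of the section is $\partial_D$, up to sign. As $S_D$ is normal, $\partial_D$ is Cartier.
\end{proof}

Put $S'=S_Z$. For $s\in S'$ we have $Z_s\cdot C\leq0$ for every compact curve $C\subset Y_s$, because the class of $C$ is effective on $\tX$. So the root $Z_s$ is the fundamental cycle of a connected component of the exceptional set of $Y_s$.

\begin{proposition}\label{tworoots}
Let $D$ be a root with $Z\cdot D=0$. Then $S_D\cap S'$ is a local complete intersection of codimension $m-1$ in $S_D$.

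Let $V\subset S_D\cap S'$ be irreducible of codimension $i\leq1$, let $s\in V$ be general, and let $\Gamma$ be the connected component of the exceptional set of $Y_s$ which contains $D_s$. Then the fundamental cycle of $\Gamma$ is reduced, and $\Gamma$ is irreducible if $i=0$.
\end{proposition}

\begin{proof}
For any $s\in S_D\cap S'$ put $\kappa=\beta(s)-(m-1)-(m_D-1)$, and let $Z'$ be the fundamental cycle of $\Gamma$. We claim that $\kappa\geq0$, that $\kappa\geq1$ if $\Gamma$ is reducible, and that $\kappa\geq2$ if $Z'$ is not reduced.

If $Z'=Z_s$, this is Lemma \ref{inequality}(2). Otherwise $\beta(s)\geq\beta(Z_s)+\beta(Z')$ and $m_D\leq m_{Z'}$, and the claim follows from Lemma \ref{inequality}(1). Now apply Lemma \ref{codim}.
\end{proof}

\section{Differential forms on the roots}\label{forms}

Let $\cG\subset\Omega_{Y/S}$ be the subsheaf generated by the differentials of the functions on $\cX$. We approximate $\Omega_{Y/S}/\cG$ by a sheaf whose depth we can control.

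\begin{definition}
Let $\cP\subset\bigoplus_D\omega_\cD$, with the sum over all roots, be the sheaf on $Y$ of collections $(\sigma_D)$ with the following property. Whenever $D_s$ is reduced and $q$ is a smooth point of $D_s$ lying on the irreducible component $C$, we have $\sigma_D(q)=\sigma_C(q)$ in the cotangent space of $C$ at $q$.
\end{definition}

Here $C$ is identified with the root of $\tX$ in its homology class. Each $\cD$ is Cohen--Macaulay and generically reduced, hence reduced. Functions on $\cX$ are constant on the fibers of $\cD$. So restriction of forms, the second map in \eqref{koszul}, gives a map
\[
\alpha:\Omega_{Y/S}/\cG\longrightarrow\cP.
\]

\begin{proposition}\label{filtration}
The sheaf $\cP$ is coherent. It has a filtration whose graded pieces are line bundles on the spaces $\cD$, one for each root $D$.
\end{proposition}

\begin{proof}
List the roots in an order which refines the partial order of cycles. For a root $D$, define $\cP_{\leq D}$ and $\cP_{<D}$ like $\cP$, using only the roots up to $D$, respectively before $D$. This makes sense because the components of $D_s$ correspond to roots $\leq D$. It suffices to show that
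\[
0\to\omega_\cD(-\partial_D)\to\cP_{\leq D}\to\cP_{<D}\to0
\]
is exact.

Let $\cD_\partial\subset\cD$ be the preimage of $\partial_D$. By Proposition \ref{oneroot} it is Cohen--Macaulay and reduced, and its non-reduced fibers form a subset of codimension at least $2$. A section $\sigma_D$ which vanishes at the smooth points of the reduced singular fibers therefore vanishes on $\cD_\partial$. This identifies the kernel.

Let $(\sigma_A)$ be a local section of $\cP_{<D}$. Near a point $s$ with $D_s$ reduced, $\partial_D$ is a normal crossing divisor with one branch $\partial_\epsilon$ for each node $\epsilon$. Over $\partial_\epsilon$ the family $\cD$ is the union of the families of two smaller roots $A$ and $A'$. The pair $(\sigma_A,\sigma_{A'})$ defines a section of $\omega_\cD$ over $\partial_\epsilon$. Its value at a smooth point $q$ of a fiber is $\sigma_C(q)$, where $C$ is the component through $q$. So these sections agree over the intersections of the branches, and they glue because $\cD$ is flat over $S_D$.

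We have obtained a section of $\omega_\cD|_{\cD_\partial}$ outside a subset of codimension at least $2$. It extends, since $\cD_\partial$ is Cohen--Macaulay. Any local lift $\sigma_D\in\omega_\cD$ completes $(\sigma_A)$ to a section of $\cP_{\leq D}$.
\end{proof}

We need to understand $\alpha$ only where the fundamental cycle is reduced.

\begin{lemma}\label{reduced}
Let $\Gamma$ be a connected component of the exceptional set of $Y_s$ whose fundamental cycle is reduced, and let $q\in\Gamma$.
\begin{enumerate}
\item If $q$ is a smooth point of $\Gamma$, then $\alpha$ is an isomorphism at $q$.
\item If $\Gamma$ is irreducible, then $\cG_q$ is minimally generated by $1-\Gamma^2$ elements.
\item If $\Gamma$ has two components, then $\alpha$ is surjective at the node.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=-\Gamma^2$. Choose $g\in\cO_{\cX,\pi(q)}$ restricting to a general element of the maximal ideal of $X_s$. Its divisor on $Y_s$ is the nodal curve $\Gamma+C_1+\dots+C_d$, where the $C_i$ are discs not passing through $q$. Near $\Gamma$, the function $g$ makes $Y$ a family of nodal curves over the germ $\Sigma$ of $S\times\CC$ at $(s,0)$. By Lemma \ref{inequality}(1) the special fiber has $\beta(\Gamma)+1$ nodes $\epsilon$. Let $\delta_\epsilon\in\cO_\Sigma$ be their smoothing parameters.

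The $\delta_\epsilon$ are part of a coordinate system on $\Sigma$. To see this, consider the common kernel of their differentials. It injects into $T_sS$, because $Y_s$ is smooth and so $\partial\delta_\epsilon/\partial g\neq0$. Along its image all components of $\Gamma$ lift to first order, so the image has codimension at least $\beta(\Gamma)$. The kernel thus has codimension at least $\beta(\Gamma)+1$, as required.

The roots on $\Gamma$ are the connected subcurves $A$. Let $I_A$ be the ideal generated by the $\delta_\epsilon$ for the nodes where $A$ meets the rest of the special fiber. Over $V(I_A)\subset\Sigma$ the curve $A$ deforms as a subcurve of the fibers. Conversely, $g$ is constant on every deformation of $A$ in the family $Y$. So $S_A\cong V(I_A)$, and the universal divisor over $S_A$ is this family of subcurves.

(1) Near $q$ we have $Y=\Sigma\times\Delta$, where $\Delta$ is a disc with coordinate $y$, and $\Omega_{Y/S}=\cO\,dg\oplus\cO\,dy$. An element of $\cP_q$ is a collection of forms $h_A\,dy$ on the coordinate subspaces $V(I_A)\times\Delta$, for $A\ni q$, which agree on the intersections. Functions on coordinate subspaces which agree on the pairwise intersections glue. Hence
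\[
\cP_q=\Big(\cO_{Y,q}\Big/\bigcap_{A\ni q}I_A\Big)\,dy,
\]
and $\alpha$ is surjective.

Let $\mu_i$ be the product of the $\delta_\epsilon$ along the path from $q$ to $C_i$. The $\mu_i$ generate the monomial ideal $\bigcap I_A$. They clearly belong to it. Conversely, given a monomial in $\bigcap I_A$, let $A$ be the union of the components of $\Gamma$ which can be reached from $q$ through nodes occurring in the monomial. The monomial lies in $I_A$ only if one of its nodes joins $A$ to some $C_i$, and then it is divisible by $\mu_i$.

As $dg\in\cG$, it remains to show that $\mu_i\,dy\in\cG$. Glue a disc to the boundary of each $C_i$, with a product structure over $\Sigma$. This gives a proper family of nodal curves of genus zero, with a section $\infty_i$ in each new disc. On this family there is a function $z_i$ with a simple pole along $\infty_i$ and no other pole. It is holomorphic near $\Gamma$, so it belongs to $\cO_{\cX,\pi(q)}$.

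On each fiber, $z_i$ maps the component containing $\infty_i$ isomorphically to $\mathbb P^1$ and is constant on the other components. So $\partial z_i/\partial y$ vanishes near $q$ exactly along $\mu_i=0$. The order of vanishing is one. Indeed, over a general point of $\delta_\epsilon=0$ we may write the node as $uv=\delta_\epsilon$ and $z_i=z+u\cdot(\text{unit})$ with $z\in\cO_\Sigma$. Then $dz_i$ is a unit multiple of $u\cdot du/u$, as a section of the relative dualizing sheaf. Hence $\partial z_i/\partial y$ is a unit multiple of $\mu_i$, which proves (1).

(2) In this case we have found that $\cG_q=\cO\,dg\oplus(\delta_1,\dots,\delta_d)\,dy$.

(3) Write the node as $uv=\delta_0$, with $\Gamma=\Gamma_1\cup\Gamma_2$ and $\Gamma_1=\{v=0\}$ in the special fiber. Let $I_i$ be generated by the parameters of the other nodes on $\Gamma_i$. The families of the roots $\Gamma_1$, $\Gamma_2$ and $\Gamma$ are $V(v,I_1)$, $V(u,I_2)$ and $V(I_1,I_2)$.

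Let $(\sigma_1,\sigma_2,\sigma)\in\cP_q$, with $\sigma=h\,du/u$. On $v=0$ the form $\sigma$ agrees with the regular form $\sigma_1$, so $h\in(u,v)$. Thus $\sigma$ is a combination of $du$ and $dv$, and after subtracting a form we may assume $\sigma=0$. Then $\sigma_1=h_1\,du$ with $h_1\in I_2$, and $\sigma_2=h_2\,dv$ with $h_2\in I_1$. The form $h_1\,du+h_2\,dv$ maps to $(\sigma_1,\sigma_2,0)$.
\end{proof}

Let $\cZ\to S'$ be the universal divisor for $Z$. For a root $D$ with $Z\cdot D=0$ put $\cD'=\cD\times_SS'$.

\begin{corollary}\label{supports}
The supports of $\ker\alpha$ and $\coker\alpha$ meet $\cZ$ and each $\cD'$ in codimension at least $2$. The support of $\coker\alpha$ meets $\cZ$ in codimension at least $3$.
\end{corollary}

\begin{proof}
By Proposition \ref{oneroot}, the non-reduced fibers of $\cZ$ have codimension $\geq3$. The nodes of the reduced fibers have codimension $\geq2$, and the nodes of those with at least three components have codimension $\geq3$. So the statements about $\cZ$ follow from Lemma \ref{reduced}.

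By Proposition \ref{tworoots} and Lemma \ref{reduced}(1), the supports miss the general fibers of $\cD'\to S_D\cap S'$. Over a general point of a subset of codimension one they contain only finitely many points. This gives the statement about $\cD'$.
\end{proof}

\section{The proof of the main theorem}\label{mainproof}

We will show that the map $T^2(\CC)\to T^2(I)$ is zero for a suitable module $I\supset\CC$. Two lemmas deal with the two outer terms of \eqref{localglobal}. The first is the heart of the proof.

Fix $q\in E$. Put $R=\cO_{Y,q}$, $R_0=\cO_{\tX,q}$ and $\Omega=(\Omega_{Y/S})_q$. We write $\cP$, $\cG$ and $\alpha$ also for their stalks at $q$. The coordinates $x_0,\dots,x_m$ on $\cX$ define a complex in degrees $-1$ and $0$,
\[
L=[R^{m+1}\to\Omega],\qquad e_j\mapsto dx_j.
\]
Let $N\subset R_0^{m+1}$ be the submodule generated by the vectors $dF_i=\sum_j(\partial F_i/\partial x_j)e_j$.

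\begin{lemma}\label{key}
Let $Y\to S$ be full. If $a\in R^{m+1}$ and $\sum a_j\,dx_j=0$ in $\Omega$, then the reduction of $a$ to $R_0^{m+1}$ lies in $N$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} \emph{A stronger statement.} The map $\alpha$ gives a morphism $L\to\cP$, and hence a map
\[
\tau:H^{-1}(L\otimes R_0)\longrightarrow H^{-1}(\cP\Lt_RR_0).
\]
Since $H^{-1}(\cP)=0$, the map $\tau$ kills the reduction of every $a\in H^{-1}(L)$. In particular it kills $N$, because the $F_i$ lift to equations for $\cX$. We will prove that
\begin{equation}\label{strong}
\ker\tau=N,
\end{equation}
which implies the lemma.

The quotient $H^{-1}(L\otimes R_0)/N$ is the kernel of $(\pi^*\Omega_X)_q\to\Omega_{\tX,q}$. The map which $\tau$ induces on it does not depend on the embedding of $\cX$ in $S\times\CC^n$, minimal or not. Indeed, expressing one system of differentials in terms of another gives a map of the corresponding complexes over $\cP$. So \eqref{strong} is intrinsic. It is trivial for a smooth germ, where we put $\cP=0$. We argue by induction on the number of exceptional curves.

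\textbf{Step 2:} \emph{Comparison with the blowup.} Let $p\in\hX$ be the image of $q$, and choose the $x_j$ as in section \ref{rational}. Put $Y'=Y\times_SS'$, $R'=\cO_{Y',q}$, $\Omega'=\Omega\otimes R'$ and $L'=L\otimes R'$.

Since $h^0(\cO_Z)=1$ and $h^1(\cO_Z)=0$, each $x_j|_\cZ$ is a function on $S'$. Subtracting functions on $S$, we may assume that all $x_j$ vanish on $\cZ$. By Nakayama's lemma $f=x_0$ then generates the ideal of $\cZ\subset Y'$ near the preimage of $p$. So the $u_j=x_j/f$ are holomorphic on $Y'$ there.

A neighborhood of the preimage of $p$ in $Y$ is a full family for the germ $(\hX,p)$. Let $\widehat\cP$ be its sheaf of forms. The $u_j$ extend to functions on this neighborhood, by section \ref{families}. Together with $f$ they embed the blown down family. Let $\widehat L\to\widehat\cP$, $\widehat N$ and $\widehat\tau$ be the objects of Step 1 for this embedding. By induction $\ker\widehat\tau=\widehat N$.

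The complex $\widehat L'=\widehat L\otimes R'$ is given by $\widehat e_0\mapsto df$ and $\widehat e_j\mapsto du_j$. In $L'$ the basis vectors $e_j'=e_j-u_je_0$, for $j\geq1$, map to $f\,du_j$. So we get an injective map of complexes $\iota:\widehat L'\to L'$, which is multiplication by $f^2$ in degree $0$ and is given in degree $-1$ by
\[
\widehat e_0\mapsto f^2e_0,\qquad\widehat e_j\mapsto fe_j'.
\]
Its cokernel is the complex
\[
W=\big[R'/(f^2)\oplus(R'/(f))^m\longrightarrow\Omega'/f^2\Omega'\big].
\]
Both terms of $W$ are Cohen--Macaulay with support $\cZ$.

On $\tX$ the chain rule for $F_i=f^2\widehat F_i$ gives
\[
dF_i=f^2\frac{\partial\widehat F_i}{\partial f}\,e_0+\sum_{j\geq1}f\frac{\partial\widehat F_i}{\partial u_j}\,e_j'=\iota(d\widehat F_i).
\]
Hence $\iota(\widehat N)=N$, by Theorem \ref{known}(3).

\textbf{Step 3:} \emph{Two vanishing statements.} Let $M$ be the complex
\[
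R^{m+1}\to\Omega\to\cP
\]
in degrees $-1,0,1$. There is a distinguished triangle $M\to L\to\cP\to M[1]$, and
\[
H^{-1}(M)=H^{-1}(L),\qquad H^0(M)=\ker\alpha,\qquad H^1(M)=\coker\alpha.
\]
We will use the following standard fact. If $G$ is a Cohen--Macaulay $R$-module, and the support of a finite module $H$ meets the support of $G$ in codimension at least $c$, then $\Ext^i_R(H,G)=0$ for $i<c$.

(a) \emph{The composite $M\to L\to L'\to W$ is zero in the derived category of $R$.}

We first check this on $H^{-1}$. Let $a\in H^{-1}(L)$. At a general point of $\cZ$, the fiber $Z_s$ is a smooth curve of self-intersection $-m$, and it is a connected component of the exceptional set. By Lemma \ref{reduced}(2), the $m+1$ forms $dx_j$ generate $\cG$ minimally there. So $a$ vanishes at such points. As $\cZ$ is reduced, the image of $a$ in $R'^{\,m+1}$ has the form $f(c_0e_0+\sum c_je_j')$. Then
\[
c_0\,df+f\sum c_j\,du_j=0.
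\]
At a general point of $\cZ$ we have $df\neq0$, since $f$ is an equation for the smooth curve $Z_s$. Hence $c_0\in(f)$, and $a$ maps to zero in $W^{-1}$.

The complex $W$ lives in degrees $\geq-1$. It follows that the composite factors through the truncation of $M$ in degrees $\geq0$. This truncation has no nonzero morphisms to $W$, because for $b=-1,0$ Corollary \ref{supports} gives
\[
\Ext^{-b}_R(\ker\alpha,W^b)=0,\qquad\Ext^{1-b}_R(\coker\alpha,W^b)=0.
\]

(b) \emph{We have $\Hom(M,\widehat\cP\Lt_RR')=0$ in the derived category of $R$.}

The roots of $(\hX,p)$ satisfy $Z\cdot D=0$. By Proposition \ref{filtration}, the module $\widehat\cP$ is filtered by the modules $\cO_{\cD,q}$ for these roots. By Proposition \ref{tworoots}, the $m-1$ equations of $S'$ form a regular sequence on each of them. So $\widehat\cP\Lt_RR'$ is a module $\widehat\cP'$ in degree zero, filtered by the Cohen--Macaulay modules $\cO_{\cD',q}$. Corollary \ref{supports} now gives
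\[
\Hom_R(\ker\alpha,\widehat\cP')=\Ext^1_R(\coker\alpha,\widehat\cP')=0,
\]
and (b) follows.

\textbf{Step 4:} \emph{Conclusion.} Put $M'=M\Lt_RR'$. By (a) and adjunction, $M'\to L'\to W$ is zero in the derived category of $R'$. So $M'\to L'$ factors as
\[
M'\overset{\lambda}{\longrightarrow}\widehat L'\overset{\iota}{\longrightarrow}L'.
\]
By (b) and adjunction, the composite of $\lambda$ with $\widehat L'\to\widehat\cP'$ is zero.

Now apply $\Lt_{R'}R_0$. An element $a_0\in\ker\tau$ is the image of some $z\in H^{-1}(M\Lt_RR_0)$. Then $\lambda(z)\in\ker\widehat\tau=\widehat N$, and so $a_0=\iota\lambda(z)\in N$. This proves \eqref{strong}.
\end{proof}

The second lemma is a version on $\tX$ of an argument from \cite[Section 3]{CG}.

\begin{lemma}\label{locallytrivial}
The map $T^2_X\to H^0(\tX,\cF^2(\CC))$ is zero.
\end{lemma}

\begin{proof}
Let $\phi$ represent a class in $T^2_X$, and let $q\in E$. We must find $\psi_i\in R_0$ with $\phi(r)=\sum r_i\psi_i$ for all relations $r$. This statement does not depend on the chosen equations, and we prove it by induction on the number of exceptional curves. By Theorem \ref{known}(4) we may assume $m\geq4$.

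The values of $\phi$ lie in $\fm$. Indeed, their constant terms on a minimal set of relations form a constant vector which is killed by the linear parts of the second syzygies. The tangent cone is Cohen--Macaulay of codimension $m-1\geq3$, so the dual of its minimal resolution is exact at this spot. By minimality the vector is zero.

Since $T^2_X$ is a torsion module, $\phi(r)=\sum r_i\psi_i'$ for some meromorphic functions $\psi_i'$. Let $p\in\hX$ be the image of $q$. For a relation $\widehat r$ among the $\widehat F_i$ at $p$, put $\widehat\phi(\widehat r)=\sum\widehat r_i\psi_i'$. On the generators $r/f$ this takes the values $\phi(r)/f\in\cO_{\hX,p}$. So $\widehat\phi$ represents a class in $T^2$ of the germ $(\hX,p)$. By induction, or because $p$ is smooth, there are $\psi_i\in R_0$ with $\phi(r)/f=\sum(r_i/f)\psi_i$ for all $r$. Now multiply by $f$.
\end{proof}

We can now prove the theorem from the introduction.

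\begin{theorem}\label{main}
For every rational surface singularity $X$, the obstruction map $(\fj/\fn\fj)^*\to T^2_X$ is an isomorphism, and $\fj\cap\fa^2\subset\fn\fj$.
\end{theorem}

\begin{proof}
Let $Y\to S$ be the semi-universal deformation of $\tX$. Let $\mathbb I$ be the injective hull of $\CC$ over $B$. It is the union of its submodules $I\supset\CC$ of finite length. We claim that for $I$ large enough the image of $\cF^1(\CC)\to\cF^1(I)$ has finite support.

Choose a point $q$ on a component $E_j$, and let $\mathfrak p\subset R$ be the prime ideal of $E_j$. A germ of $\cF^1(\CC)$ at $q$ is represented by a map $\varphi:R_0^k\to R_0$ which kills the relations among the $F_i$. Away from $E$ these relations generate the kernel of the surjection $R_0^k\to N$ given by the $dF_i$. As $R_0$ is a domain, $\varphi$ factors through $N$. By Lemma \ref{key} we may therefore form the composite
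\[
\varphi':H^{-1}(L)\longrightarrow N\longrightarrow R_0\subset R\otimes_B\mathbb I.
\]
The obstruction to extending $\varphi'$ from $H^{-1}(L)$ to $R^{m+1}$ lies in
\[
\Ext^1_R(\cG,R\otimes_B\mathbb I)=\Ext^2_R(\Omega/\cG,R\otimes_B\mathbb I).
\]

This module vanishes after localization at $\mathfrak p$. Indeed, put $d=\dim S$. The ring $R_{\mathfrak p}$ is regular of dimension $d+1$, and $R_{\mathfrak p}\otimes_B\mathbb I=H^d_{\fm_B}(R_{\mathfrak p})$. Applying $\Gamma_{\fm_B}$ to the minimal injective resolution of $R_{\mathfrak p}$ shows that this module has injective dimension one.

So $\varphi'$ extends to a map $R^{m+1}\to R_{\mathfrak p}\otimes_BI$ for some $I$ of finite length. The gradients of the equations of $\cX$ lie in $H^{-1}(L)$ and reduce to the $dF_i$. The extension thus shows that $\varphi$ becomes zero in $\cF^1(I)_q$ localized at $\mathfrak p$. The sheaf $\cF^1(\CC)$ is coherent and supported on $E$, so one $I$ works for all $\varphi$ and all $j$. This proves the claim.

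For such an $I$ the map $H^1(\cF^1(\CC))\to H^1(\cF^1(I))$ is zero. By Lemma \ref{locallytrivial} and \eqref{localglobal}, the map $T^2(\CC)\to T^2(I)$ is then zero. So the connecting map
\[
T^1(I/\CC)\longrightarrow T^2(\CC)=T^2_X
\]
is surjective.

Choose an Artinian quotient $\overline B$ of $B$ over which $I$ is a module, and consider the trivial square-zero extensions
\[
C'=\overline B\oplus I\longrightarrow C=\overline B\oplus I/\CC.
\]
An element of $T^1(I/\CC)$ defines a deformation of $X$ over $C$ which restricts to $\cX$ over $\overline B$. Its image under the connecting map is, up to sign, the obstruction to extending this deformation to $C'$. Hence every class in $T^2_X$ is an obstruction, and $\ob$ is an isomorphism.

By versality, each of these deformations is induced by a map $Q\to C$ lifting the map $Q\to B\to\overline B$, and the latter kills $\fa$. A lift $h:Q\to C'$ then satisfies $h(\fa)\subset I$, so $h(\fa^2)=0$. We have just seen that the restrictions $h|_\fj$ give all linear forms on $\fj/\fn\fj$. They vanish on $\fj\cap\fa^2$, so $\fj\cap\fa^2\subset\fn\fj$.
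\end{proof}

The formula for the number of equations in the introduction follows by iterating \eqref{formulas}. In the sums below, $\nu$ has the same range as there.

\begin{corollary}
For every rational surface singularity, the minimal number of equations for the base space exceeds the codimension of the Artin component in $T^1_X$ by exactly $\sum_\nu(e_\nu-3)(e_\nu-4)$. In particular this difference depends only on the dual graph.
\end{corollary}

\begin{proof}
The Artin component has dimension $h^1(\Theta_{\tX})$. Iterating the first formula in \eqref{formulas}, as in the introduction of \cite{CG}, shows that its codimension is $\sum_\nu(e_\nu-4+c(X_\nu))$. The correction terms cancel in the difference.
\end{proof}

\begin{corollary}
Suppose that the fundamental cycle of $X$ is almost reduced and that the dual graph has no $3$-configurations, in the sense of \cite{Gu}. Then the minimal number of equations for the base space is $\sum_\nu(e_\nu-2)(e_\nu-4)$. This applies to all quasi-determinantal rational surface singularities, and so to all quotient surface singularities.
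\end{corollary}

\begin{proof}
Both hypotheses pass to connected subgraphs, and hence to the $X_\nu$. The main theorem of \cite{Gu} bounds $c(X_\nu)$ by the number of $3$-configurations, so $c(X_\nu)=0$.
\end{proof}

\begin{remark}
Theorem \ref{main} does not compute $c(X)$, but it determines its role. In \eqref{formulas} each unit of $c(X)$ adds one variable and one indispensable equation to the base space.
\end{remark}

\end{document}
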